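# RELATIONS BETWEEN STRATA CLASSES IN GENUS TWO

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

**0.1. Relations between strata.** The strata algebra $S^*_{g,n}$ has a basis of stable graphs of genus $g$ with $n$ legs, decorated by monomials in $\psi$ and $\kappa$ classes. It maps onto the tautological subring $R^*(\overline M_{g,n})$ of the Chow ring, and from there to cohomology. Denote the two kernels by $I^{CH}\subset I^H$. The problem is to describe them.

For $g=0$ this was done by Kontsevich and Manin ([KM], Theorem 2.2): all relations come from inserting the WDVV relation at a vertex. For $g=1$ one has only to add Getzler's relation [P1]. For arbitrary $g$, Pixton [Pi] defined a space $P$ of *3-spin relations*, and $P\subset I^{CH}$ by [PPZ], [J]. *Pixton's conjecture* says that $P=I^{CH}$. A folklore conjecture says that $I^{CH}=I^H$. Both hold for $g\le1$. This note treats $g=2$.

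**0.2. Earlier work.** The equality $P=I^H$ has been checked on $\overline M_{2,n}$ for $n\le4$ [BW]. Further cases are known on the compact type locus [CLS]. A counterexample to Pixton's conjecture in genus $10^{60}$ is proposed in [O].

The closest work is [CKP], by Canning, Kong, Pandharipande, Petersen, Pixton and Schmitt. They construct a class $\mathsf Q\in S^9_{2,14}$ which lies in $I^H$ but not in $P$. Thus one of the two conjectures fails on $\overline M_{2,14}$, and they ask which (Question 1.5). They show that a conjecture of Harder would imply $\mathsf Q\notin I^{CH}$. They also report two unverified computational arguments for this at the prime $19$.

**0.3. Results.** Maeda's conjecture implies that the normalized cusp eigenforms for $SL_2(\mathbf Z)$ of each weight form one Galois orbit. It has been verified for all weights below $14000$ [GM].

**0.3.1. Theorem.** *a) Pixton's conjecture holds on $\overline M_{2,n}$ for $n\le13995$. For arbitrary $n$ it holds in each degree $r$ with $\min(r,n+4-r)<7000$. Maeda's conjecture implies it for all $n$ and $r$.*

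*b) The map $R^*(\overline M_{2,n})\to H^*(\overline M_{2,n})$ is injective if and only if $n\le13$. The class $\mathsf Q$ is nonzero in the Chow ring. Its $S_{14}$-translates span the kernel for $n=14$, which has dimension $429$.*

*c) For every $n$, the 3-spin relations span all relations on the compact type locus $M^{ct}_{2,n}$, both in the Chow ring and in cohomology.*

By [CKP], Theorem 1.7, part b) implies that $I^{CH}\ne I^H$ whenever $g\ge2$ and $g+n\ge16$.

Parts a) and b) follow from estimates valid for all $n$. Normalize $L(f,s)$ so that its centre is $s=\frac12$. Let $s'_k$ be the number of normalized cusp eigenforms of level one and weight $k$ with $L(f,\frac12)=0$. Call $f$ *exceptional* if the $L$-functions of all its Galois conjugates vanish at $\frac12$ to order at least two. Let $e_k$ be the number of exceptional forms of weight $k$. No exceptional form is known.

Let $C[n]$ be the Fulton–MacPherson space of a smooth curve $C$ of genus two. Let $\mu_a(n,r)$ be the multiplicity in $H^{2r-4}(C[n])$ of the representation $V_{a,a}$ of $Sp_4$ with highest weight $(a,a)$. It is nonzero exactly when $a\le r-2\le n-a$.

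**0.3.2. Theorem.** *For all $n$ and $r$, in degree $r$ on $\overline M_{2,n}$ we have*
$$\dim I^{CH}/P\le\sum_{a\ge1}e_{2a+4}\,\mu_a(n,r),\tag{0.1}$$
$$\sum_{a\ge1}(s'_{2a+4}-e_{2a+4})\,\mu_a(n,r)\le\dim I^H/I^{CH}\le\sum_{a\ge1}s'_{2a+4}\,\mu_a(n,r).\tag{0.2}$$

We do not prove Pixton's conjecture in genus two for all $n$ unconditionally. By (0.1) it would follow from the absence of exceptional forms, which remains open.

**0.4. The method.** In §1 we prove Theorem 0.3.1 c). In §2 we reduce Theorem 0.3.2 to a Main Lemma, which says that certain Eisenstein classes on $\mathcal A_2$ do not come from higher Chow cycles.

The proof of the Main Lemma is modelled on modular units. At a cusp, the logarithm of the absolute value of a unit behaves like $A\operatorname{Im}\tau+B$. One can compute $B$ from an Eisenstein series, or from the leading coefficient of the $q$-expansion. In our situation the first computation gives a nonzero multiple of $A\cdot L'(f,\frac12)$ (§3). The second gives zero, because of good reduction at all primes (§4).

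The idea that the constant term of this Eisenstein series should measure a height is Harder's [H]; see also [Sc]. Its relevance to tautological relations is explained in [CKP]. Tautological correspondences are used in §1 as in [PTY].

**0.5. Conventions.** Chow groups and cohomology have rational coefficients. Cycles are defined over $\mathbf Q$; extension to $\mathbf C$ does not change $I^{CH}$. The spaces $P$ are ideals, stable under pushforward and pullback by gluing and forgetful maps ([Pi], Proposition 1).

Identify $M_2^{ct}$ with the stack $\mathcal A_2$ of principally polarized abelian surfaces. Let $\pi:M^{ct}_{2,n}\to\mathcal A_2$ be the forgetful map and $i:\mathcal A_{1,1}\to\mathcal A_2$ the divisor of products. Denote by $\mathbb V_{a,b}$ the local system of weight $a+b$ attached to $V_{a,b}$. Tate twists are often omitted. We use the following results.

**0.5.1. Theorem (Petersen).** *a) ([P1]; see also [CLS], §3.) The even cohomology of $\overline M_{1,n}$ is tautological, and $P=I^H$ there.*

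*b) ([P3], 3.1–3.2.) Restriction to a fibre of $M^{rt}_{1,n}\to M_{1,1}$, or of $M^{rt}_{2,n}\to M_2$, identifies tautological cohomology with the monodromy invariants.*

*c) ([P3], 2.1.) We have $R\pi_*\mathbf Q\cong\bigoplus_q(A^q\oplus i_*B^q)[-q]$. Here $A^q$ and $B^q$ are pure of weight $q$, and are sums of Tate twists of local systems attached to representations of $Sp_4$ and $SL_2\wr S_2$ respectively.*

*d) ([P3], see 3.5.) The Gysin map $H^0(\mathcal A_{1,1},\mathbb V_{a,b})\to H^2(\mathcal A_2,\mathbb V_{a,b})$ is injective unless $a=b=2$.*

*e) ([P2], Theorem 2.1 and its proof, dualized.) The odd cohomology of $\mathbb V_{a,b}$ on $\mathcal A_2$ lies in degree $3$. Its graded piece of weight $a+b+4$ vanishes unless $a=b>0$. The group*
$$N_a:=\operatorname{gr}^W_{2a+4}H^3(\mathcal A_2,\mathbb V_{a,a})$$
*is of Tate type and has dimension $s'_{2a+4}$. For odd $a$, the subspace $W_{2a+3}H^3$ is the image of $H^3_c$. The Hodge types of weight greater than $2a+4$ are then among $(2a+3,a+1)$, $(a+1,2a+3)$ and $(2a+3,2a+3)$.*

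## § 1. Curves of compact type

**1.1. Small $n$.** Say that $P$ is *complete* on an open union of strata if its restriction spans all cohomological relations there. Completeness persists when we remove boundary divisors whose normalizations have only tautological even cohomology. Indeed, a class vanishing on the complement is pushed forward from these normalizations ([D], 8.2.8).

Hence $P$ is complete on $M^{ct}_{1,n}$. By [BW], Proposition 5.2, it is complete on $M^{ct}_{2,n}$ and $M^{rt}_{2,n}$ for $n\le4$. By [CLS], §2, it is complete in degree $3$ on $M^{ct}_{2,6}$, and so on $M^{rt}_{2,6}$. These two results and [GM] are the only computer calculations that we use.

**1.2. Rational tails.** Tavakol's presentation [T] now shows that $P$ is complete on $M^{rt}_{2,n}$ for all $n$. We recall the argument.

Let $o_i\in H^2(C^n)$ be half the canonical class of the $i$-th factor, and put $b_{ij}=\Delta_{ij}-o_i-o_j$. By the fundamental theorems of invariant theory, these classes generate $H^*(C^n)^{Sp_4}$. The relations are
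$$o_i^2=o_ib_{ij}=0,\qquad b_{ij}^2=-4o_io_j,\qquad b_{ij}b_{il}=o_ib_{jl},\qquad\sum b_{i_1i_2}b_{i_3i_4}b_{i_5i_6}=0,$$
where the sum runs over the pairings of six distinct indices. By 1.1 and pullback, they hold modulo $P$.

The ring $H^*(C[n])^{Sp_4}$ is obtained by adjoining the boundary divisors, subject to the relations of [FM]. These are formal consequences of the genus zero relations. We thus obtain a homomorphism from $H^*(C[n])^{Sp_4}$ to the strata algebra of $M^{rt}_{2,n}$ modulo $P$. It is surjective, because the $\kappa$ classes of positive degree on $M_2$ vanish modulo $P$. Its composition with restriction to $C[n]$ is the identity. So the restriction is injective.

**1.3. Fibre classes.** Put $\Delta=\pi^{-1}(\mathcal A_{1,1})$. Let $S^\Delta$ be the span of the decorated trees with two vertices of genus one. An element $z\in S^\Delta$ has a class in $H^*_\Delta(M^{ct}_{2,n})$. The map $\Delta\to\mathcal A_{1,1}$ is a topological fibre bundle. So $z$ also has a *fibre class* $[z]_F\in H_*(F)$, where $F$ is the fibre over a product $E\times E'$.

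**1.3.1. Lemma.** *If $[z]_F=0$, then $z$ is a 3-spin relation on $M^{ct}_{2,n}$.*

**Proof.** The variety $F$ has normal crossings. Its components $F_J$ are indexed by the set $J$ of markings on the side of $E$. Each is a product of two fibres of the genus one maps in 0.5.1 b). A nonempty double intersection has the same form, with an additional factor $\overline M_{0,m}$. By [D], 8.2.5, the sequence
$$\bigoplus H_*(F_J\cap F_{J'})\xrightarrow{\ \delta\ }\bigoplus H_*(F_J)\longrightarrow H_*(F)$$
is exact.

Write $z$ as the pushforward of a family $(z_J)$ of formal classes on products of two genus one spaces, symmetric under exchange of the sides. Its restriction to $\coprod F_J$ equals $\delta y$ for some $y$. The monodromy of $SL_2(\mathbf Z)^2$ is semisimple, so we can take $y$ invariant. By 0.5.1 b), it is then the restriction of a formal class, again denoted $y$.

By 0.5.1 b) and 1.1, each component of $(z_J)-\delta y$ is a combination of 3-spin relations on the two factors. The pushforward of $\delta y$ vanishes formally. ∎

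**1.4. Proof of Theorem 0.3.1 c).** Let $z$ be a cohomological relation of degree $r$ on $M^{ct}_{2,n}$. By 1.2 we may assume that $z\in S^\Delta$. By 0.5.1 c),
$$H^{2r}_\Delta(M^{ct}_{2,n})=\bigoplus_qH^{2r-2-q}(\mathcal A_{1,1},A^q)\oplus H^{2r-q}(\mathcal A_{1,1},B^q).$$
The map to $H^{2r}(M^{ct}_{2,n})$ is the Gysin map on the first summands and the identity on the second. The fibre class is the component in the two groups $H^0$. Hence, by 0.5.1 d), $[z]_F$ is a section of the $\mathbb V_{2,2}$-isotypic part of $A^{2r-2}$.

The representation $V_{2,2}$ occurs in $H^4(C[4])$. So the projector onto this isotypic part can be written as $\sum u_jv_j$, with equivariant maps
$$H^{2r-2}(C[n])\xrightarrow{v_j}H^4(C[4])\xrightarrow{u_j}H^{2r-2}(C[n]).$$
The map $C[n+4]\to C[n]\times C[4]$ is birational. Therefore each $u_j$ and $v_j$ consists of pullback to $C[n+4]$, multiplication by an invariant class, and pushforward. By 0.5.1 b), these maps lift to operations on formal classes. The operations preserve $P$, $S^\Delta$ and cohomological relations.

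On cohomology with supports they are induced by morphisms of complexes on $\mathcal A_2$. Sections of $A^{2r-2}$ enter among the fibre classes through the functorial edge map
$$R^2i^!(R^{2r-2}\pi_*\mathbf Q)\to R^{2r}i^!(R\pi_*\mathbf Q).$$
So the operations act on these sections through the given maps of representations.

Thus $z-\sum u_jv_j(z)$ has zero fibre class, and is a 3-spin relation by 1.3.1. Each $v_j(z)$ is a relation on $M^{ct}_{2,4}$, hence a 3-spin relation by 1.1. So $z$ is one too. The statement for Chow rings follows from $P\subset I^{CH}$. ∎

## § 2. Nonseparating nodes and the additive structure of $R^*(\overline M_{2,n})$

**2.1. The remaining relations.** Fix $n$ and $r$, and put $m=n+3-r$. Let $\Delta_0=\overline M_{2,n}\setminus M^{ct}_{2,n}$. Let $T\subset H_{2m}(\Delta_0)$ be the image of $H_{2m}(\overline M_{1,n+2})$, that is, the part of lowest weight. The long exact sequence of the pair identifies
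$$K:=\operatorname{gr}^W_{2r}H^{2r-1}(M^{ct}_{2,n})$$
with the kernel of $T\to H^{2r}(\overline M_{2,n})$.

**2.1.1. Proposition.** *Gluing induces a surjection $K\to I^H/P$. Moreover,*
$$K=\bigoplus_{a\ge1}N_a\otimes\operatorname{Hom}_{Sp_4}\bigl(V_{a,a},H^{2r-4}(C[n])\bigr).\tag{2.1}$$

**Proof.** By 0.5.1 a), the map $S^{r-1}_{1,n+2}\to T$ is surjective. Let $y$ be in its kernel. By [D], 8.2.5, the homology class of $y$ equals $(p_{1*}-p_{2*})y'$ for a class $y'$ on the fibre square of $\overline M_{1,n+2}$ over $\overline M_{2,n}$.

This fibre square is a disjoint union of products of moduli spaces of total genus at most one. So $y'$ lifts to a formal class. Then $y-(p_{1*}-p_{2*})y'$ lies in $P$, and gluing kills $(p_{1*}-p_{2*})y'$ formally. We obtain a well-defined map $T\to S^r_{2,n}/P$. Its image contains $I^H/P$ by Theorem 0.3.1 c), and the preimage of $I^H/P$ is $K$.

To compute $K$, use 0.5.1 c). The sheaves $A^q$ contribute (2.1), by 0.5.1 e). On $\mathcal A_1\times\mathcal A_1$, odd cohomology occurs only for $\mathbb V_b\boxtimes\mathbf Q$ and $\mathbf Q\boxtimes\mathbb V_b$ with $b>0$. It lies in degree one and has weights $b+1$ and $2b+2$. The weight $b+2$ does not occur, so the sheaves $B^q$ contribute nothing. ∎

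**2.2. Higher Chow cycles.** Fix $a\ge1$ and put $p=a+2$. Let $\mathcal X$ be the $a$-th fibre power of the universal abelian surface over $\mathcal A_2$. It has dimension $2p-1$, and $H^3(\mathcal A_2,\mathbb V_{a,a})$ is a direct summand of the mixed Hodge structure $H^{2p-1}(\mathcal X)$.

An element $\xi\in CH^p(\mathcal X,1)$ has a class $\operatorname{cl}(\xi)\in H^{2p-1}(\mathcal X)$, which is rational and lies in $F^p\cap W_{2p}$. Such a Hodge class is determined by its image in $\operatorname{gr}^W_{2p}$. In particular, if this image is in $N_a$, the class itself lies in $H^3(\mathcal A_2,\mathbb V_{a,a})$. Let $N_a^0\subset N_a$ consist of the elements obtained in this way.

**2.2.1. Main Lemma.** $\dim N_a^0\le e_{2a+4}$.

**2.3. Deduction of Theorem 0.3.2 from the Main Lemma.** Let $K^0\subset K$ be the preimage of $I^{CH}/P$. Then $K^0$ maps onto $I^{CH}/P$, and $K/K^0\cong I^H/I^{CH}$. So it suffices to prove that
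$$K^0\subset\bigoplus_aN_a^0\otimes\operatorname{Hom}_{Sp_4}\bigl(V_{a,a},H^{2r-4}(C[n])\bigr).\tag{2.2}$$

Represent $x\in K^0$ by a tautological cycle on $\Delta_0$. This cycle is rationally equivalent to zero on $\overline M_{2,n}$. By the localization sequence, it is the boundary of some $\xi\in CH^r(M^{ct}_{2,n},1)$. The image of $\operatorname{cl}(\xi)$ in $K$ is $x$.

Take an equivariant map $\lambda:H^{2r-4}(C[n])\to V_{a,a}$. It is given by an invariant class on $C[n]\times\operatorname{Jac}(C)^a$. By invariant theory, this class is a polynomial in boundary divisors, canonical classes, and pullbacks of theta and Poincaré classes. These exist over $\mathbf Q$ in the universal family over $M_2$. Taking closures, we get a correspondence $\gamma$ on $M^{ct}_{2,n}\times_{\mathcal A_2}\mathcal X$.

The correspondence respects the Leray filtrations. On both sides, only Leray degree $3$ contributes to the relevant graded piece of the weight filtration. Hence the class of $\gamma_*\xi\in CH^p(\mathcal X,1)$ has image $(1\otimes\lambda)(x)\in N_a$. So $(1\otimes\lambda)(x)\in N_a^0$ for every $\lambda$, which is (2.2). ∎

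**2.4. Proof of Theorem 0.3.1 a), b).** First, every weight $k$ with a nonzero cusp form has an eigenform which is not exceptional (cf. [CF]). Let $G$ be the discriminant form multiplied by $E_4^j$ or $E_4^jE_6$, so as to have weight $k$. Then $G(iy)>0$ for $y>1$. Its completed $L$-function is
$$\int_1^\infty G(iy)\,y^{k/2}\bigl(y^{s-1/2}+(-1)^{k/2}y^{1/2-s}\bigr)\frac{dy}y.$$
At $s=\frac12$ this has a positive value if $4\mid k$, and a positive derivative otherwise. Expanding $G$ in eigenforms proves the claim.

Thus $e_k=0$ whenever the eigenforms of weight $k$ form one Galois orbit. Only weights $k\le2\min(r,n+4-r)$ occur in (0.1). This proves a).

We also obtain $s'_k=0$ for $k\le16$, while $s'_{18}=1$ and $e_{18}=0$. So (0.2) gives the first assertion of b). For $n=14$ the only contribution is $\mu_7(14,9)$. This is the multiplicity of $V_{7,7}$ in $H^1(C)^{\otimes14}$, namely $429$. By [CKP], Corollary 1.4, $\mathsf Q$ generates in $I^H/P$ the representation $(2^7)$ of $S_{14}$, which has this dimension. Finally, $P=I^{CH}$ by a). ∎

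It remains to prove the Main Lemma. For even $a$ the functional equation has sign $+1$, and the vanishing of $L(f,\frac12)$ is Galois invariant [Sh]. Hence $\dim N_a=s'_{2a+4}=e_{2a+4}$, and there is nothing to prove.

## § 3. Eisenstein series

From now on $a$ is odd, $p=a+2$, and $f$ is a normalized cusp eigenform of weight $2p$. Thus $L(f,\frac12)=0$. We put $d^c=(\partial-\bar\partial)/2\pi i$.

**3.1. The cusp.** The orbifold $\mathcal X(\mathbf C)$ is the quotient of $\mathbb H_2\times(\mathbf C^2)^a$ by $Sp_4(\mathbf Z)\ltimes\mathbf Z^{4a}$. Write the coordinates as $Z=X+iY$ and $z_j=x_j+iy_j$, and collectively as $\mathbf z=\mathbf x+i\mathbf y$. Let $\Gamma_\infty\subset Sp_4(\mathbf Z)$ be the Siegel parabolic subgroup. Let $\mathcal U$ be the quotient by $\Gamma_\infty\ltimes\mathbf Z^{4a}$. It covers $\mathcal X(\mathbf C)$, and is a bundle of compact tori, with coordinates $\mathbf x$, over
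$$B=\{\mathbf y:Y>0\}/(GL_2(\mathbf Z)\ltimes\mathbf Z^{2a}).$$
The last group acts linearly on $\mathbf z$. Let $M$ be the local system on $B$ spanned over $\mathbf Q$ by the linear functions $-\log|q|$, where $q$ is a monomial in the $e^{2\pi i\mathbf z_l}$.

Call a form on $\mathcal U$ *toric* if its coefficients do not depend on $\mathbf x$. Its *torus degree* is its degree in $d\mathbf x$. Through $m\mapsto d^cm$, the toric forms of torus degree $j$ become the de Rham complex of $B$ with coefficients in $\wedge^jM$. This gives a decomposition
$$H^*_c(\mathcal U)=\bigoplus_jH_c^{*-j}(B,\wedge^jM).$$
It is rational, being the eigenspace decomposition for multiplication by an integer on the tori.

Introduce coordinates $t,w,u_j$ on $B$, with $\operatorname{Im}w>0$, by
$$t=\sqrt{\det Y},\qquad Y=\frac t{\operatorname{Im}w}\begin{pmatrix}1&-\operatorname{Re}w\\-\operatorname{Re}w&|w|^2\end{pmatrix},\qquad u_j=Y^{-1}y_j.$$
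The dilation $s_\tau(\mathbf x,\mathbf y)=(\mathbf x,\tau\mathbf y)$ changes only $t$. Fix a smooth function $\chi(t)$ equal to $0$ for small $t$ and to $1$ for large $t$.

Call a form on $\mathcal X(\mathbf C)$ *moderate* if it and all its derivatives have polynomial growth on Siegel sets. Automorphic forms are moderate. So are forms with logarithmic singularities on a toroidal compactification. On a region $t_0\le t\le t_1$ of $\mathcal U$, such forms and their derivatives grow polynomially in $\operatorname{Im}w$. We call forms on $\mathcal U$ with this property moderate as well.

**3.2. The forms $\phi_f$.** Put $e=(w,1)^T$ and $e'=(1,-w)^T$. Then
$$Ye=it\,e',\qquad e^TYe=0,\qquad e^TdY\,e=-2it\,dw.$$
The translation invariant vertical $(1,0)$-forms are the entries of
$$Dz_j=dz_j-dZ\,u_j=(dx_j-dX\,u_j)+iY\,du_j.$$
Define
$$\phi_f^+=2^{-p}t^{1-p}f(w)\;(e^TdZ\,e)\wedge(e^Td\bar Z\,e)\wedge\prod_{j=1}^a(e^TDz_j)\wedge(e^T\overline{Dz_j}).\tag{3.1}$$
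The identities above give
$$\phi^+_f=f(w)\,dw\wedge\Omega(w),\qquad\Omega(w)=e^TdX\,e\wedge\prod_je^T(dx_j-dX\,u_j)\wedge e'^Tdu_j.\tag{3.2}$$

The product of one-forms in (3.1) has degree $2p$ in $e$. So $\phi^+_f$ is invariant under $SL_2(\mathbf Z)$. Let $\phi_f$ be the sum of $\phi_f^+$ and its pullback by $\operatorname{diag}(1,-1)$, which is $\pm\overline{\phi_f^+}$. This is a toric form on $\mathcal U$, of type $(p-1,p-1)$ and torus degree $p-1$. It is invariant under $s_\tau$.

Since $e^TYe=0$, the covectors $e^TDz_j$ and $e^T\overline{Dz_j}$ span a Lagrangian plane. Hence $\phi_f$ is a $2$-form on $\mathbb H_2$ with values in $\mathbb V_{a,a}$.

**3.2.1. Lemma.** *We have $d\phi_f=0$, and for any function $h(t)$,*
$$dd^c(h\,\phi_f)=h''\,dt\wedge d^ct\wedge\phi_f.\tag{3.3}$$
*The integral $\int_{t=1}d^ct\wedge\phi_{f'}\wedge\phi_f$ is a nonzero multiple of the Petersson product of $f$ and $f'$.*

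**Proof.** For fixed $w$, the differential of $e^T(dx_j-dX\,u_j)$ is $e^TdX\wedge du_j$. Modulo $e'^Tdu_j$ this is divisible by $e^TdX\,e$. So $\Omega(w)$ is closed for fixed $w$. It is holomorphic in $w$, so (3.2) is closed.

The form $d^ct$ is a constant multiple of $e^TdX\,\bar e/(w-\bar w)$. The derivative of this expression in $\bar w$ is $e^TdX\,e/(w-\bar w)^2$. So $dd^ct$ lies in the ideal generated by $dw$ and $e^TdX\,e$. Therefore $dd^ct\wedge\phi_f=0$, which gives (3.3).

Finally, $\phi^+_{f'}\wedge\phi_f^+=0$. Since $e$ and $\bar e$ are independent, $d^ct\wedge\Omega\wedge\overline\Omega$ is a nonzero constant times $(\operatorname{Im}w)^{2p-2}$ times the coordinate volume form in $\mathbf x$ and the $u_j$. ∎

**3.3. Periods.** Consider a closed form on $\{t=1\}$ which decays exponentially in $\operatorname{Im}w$. Integrating from $\operatorname{Im}w=\infty$ and cutting off, we can write it as a compactly supported form plus the differential of an exponentially decaying one. This construction preserves the torus degree. So the form has a class in compactly supported cohomology, and its integral against a closed moderate form is the Poincaré pairing.

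In particular, for a class in $H^{2p-1}(\mathcal X,\mathbf C)$ represented by a closed moderate form $\eta$, we can put
$$\rho_f(\eta)=\int_{t=1}\eta\wedge\phi_f=\int_{\mathcal U}d\chi\wedge\eta\wedge\phi_f.\tag{3.4}$$
Any other level of $t$ gives the same value.

**3.3.1. Lemma.** *If $x$ is a rational class, the set of $f$ with $\rho_f(x)=0$ is Galois stable.*

**Proof.** The hypersurface $\{t=1\}$ is fibred in nilmanifolds over the quotient of the $w$-plane by $GL_2(\mathbf Z)$. The polynomial $\Omega(w)$ has degree $2p-2$. Its coefficients are closed invariant forms on the fibre, rational in the coframe $dX$, $dx_j-dX\,u_j$, $du_j$.

Integration of $x\wedge\Omega$ along the fibre therefore gives a rational class $x'\in H^1(SL_2(\mathbf Z),\operatorname{Sym}^{2p-2})$. It is an eigenvector of $\operatorname{diag}(1,-1)$. By (3.2), $\rho_f(x)$ is a nonzero multiple of the pairing of $x'$ with the Eichler–Shimura class of $f$. It vanishes exactly when the $f$-component of $x'$ does. This condition is Galois stable. ∎

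**3.4. Proposition.** *There is a moderate $\mathbb V_{a,a}$-valued form $E_f$ on $\mathcal X(\mathbf C)$, of type $(p-1,p-1)$, with $dd^cE_f=0$. Its constant term along the Siegel parabolic is $(t+c_f)\phi_f$, and its constant terms along the other proper standard parabolics vanish. The number $c_f$ is a nonzero multiple of $L'(f,\frac12)$.*

**Proof.** Consider
$$E(\nu)=\sum_{\gamma\in\Gamma_\infty\backslash Sp_4(\mathbf Z)}\gamma^*(t^\nu\phi_f).$$
By (3.1), the invariant norm of $t^\nu\phi_f^+$ is proportional to $t^{\nu+1}(\operatorname{Im}w)^p|f(w)|$. So $E(\nu)$ is a vector-valued Eisenstein series for the normalized induction of $\pi_f\otimes|\det|^{\nu-1/2}$, spherical at all finite places.

We use the general theory ([MW], II.1.7 and IV.1). The series continues meromorphically. Its only nonzero constant term is along the Siegel parabolic, and it is holomorphic wherever this constant term is.

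We determine its type under the maximal compact subgroup $U(2)$. At $Z=i$ the isotropic vectors $e$ and $\bar e$ are orthogonal for the hermitian form. So the product in (3.1) is an extremal vector of weight $(p,-p)$. The second summand of $\phi_f$ gives a translate of this vector by $O(2)$.

By Frobenius reciprocity, every $U(2)$-type $(m_1,m_2)$ of the induced representation has $m_1-m_2\ge2p$, and $(p,-p)$ occurs once. It is therefore the minimal type. By Vogan's theorem ([Kn], Chapter XV), minimal types survive in the Langlands quotient. Hence, for $\operatorname{Re}\nu>\frac12$, the archimedean intertwining integral acts on this type by a holomorphic, nowhere vanishing scalar $c_\infty(\nu)$.

Langlands' formula [La] now gives the constant term $(t^\nu+c(\nu)t^{1-\nu})\phi_f$, where
$$c(\nu)=c_\infty(\nu)\,\frac{L(f,\nu-\frac12)\,\zeta(2\nu-1)}{L(f,\nu+\frac12)\,\zeta(2\nu)}.$$
At $\nu=1$ the zero of $L$ cancels the pole of $\zeta$. So all Eisenstein series from this representation which are spherical at the finite places are holomorphic there. Put $E_f=E(1)$. Then
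$$c_f=c_\infty(1)\,\frac{L'(f,\frac12)}{2\zeta(2)L(f,\frac32)}.$$

By (3.3), $dd^cE(\nu)$ is $\nu(\nu-1)$ times the Eisenstein series of $t^{\nu-2}dt\wedge d^ct\wedge\phi_f$. That series comes from the same induced representation, so it is holomorphic at $\nu=1$. Therefore $dd^cE_f=0$. ∎

**3.5. Corollary.** *The $\rho_f$ induce a basis of the dual of $N_a\otimes\mathbf C$.*

**Proof.** Put $H=H^3(\mathcal A_2,\mathbb V_{a,a})\otimes\mathbf C$. The closed forms $d^cE_{f'}$ define classes in $H$. Their averages over the tori are $d^ct\wedge\phi_{f'}$. By 3.2.1, the $\rho_f$ are therefore linearly independent on $H$.

By (3.4) and a count of types, they vanish on $F^{p+1}$ and $\bar F^{p+1}$. By 0.5.1 e), $H=W_{2p}+F^{p+1}+\bar F^{p+1}$. So they are independent on $W_{2p}$.

They vanish on $W_{2p-1}$, because its classes are represented by compactly supported forms, and a level $t\gg0$ avoids any given compact subset of $\mathcal X(\mathbf C)$. Finally, their number is $s'_{2p}=\dim N_a$. ∎

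**3.6. Proposition.** *Put $\omega_f=dd^c(\chi(t)\,t\,\phi_f)$. Let $g$ be a moderate form of degree $2p-2$ on $\mathcal X(\mathbf C)$.*

*a) If $dg=0$, then $\int_{\mathcal U}g\wedge\omega_f=0$.*

*b) If $g$ has type $(p-1,p-1)$ and $dd^cg=0$, then $\int_{\mathcal U}g\wedge\omega_f=c_f\,\rho_f(d^cg)$.*

**Proof.** Let $\theta=\sum_\gamma\gamma^*\bigl(\chi(t)(t+c_f)\phi_f\bigr)$, a locally finite sum. Then $E_f-\theta$ is a smooth truncation of $E_f$. It decreases rapidly, together with its derivatives ([MW], I.2.12–13 and II.1.10). In both cases, Stokes' theorem and unfolding give
$$0=\int_{\mathcal X}g\wedge dd^c(\theta-E_f)=\int_{\mathcal U}g\wedge\omega_f+c_f\int_{\mathcal U}g\wedge dd^c\chi\wedge\phi_f.$$
The last integral equals $-\int dg\wedge d^c\chi\wedge\phi_f$. This is zero in case a), and $-\rho_f(d^cg)$ in case b). ∎

## § 4. Heights and the proof of the Main Lemma

**4.1. Regulators.** For a prime $\ell\ge3$, let $\mathcal X_\ell$, $\mathcal U_\ell$, $B_\ell$ be the covers with full level $\ell$ structure.

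Let $\xi\in CH^p(\mathcal X,1)$. On $\mathcal X_\ell$ it is represented by a chain $\sum(W_j,h_j)$. Here the $W_j$ are subvarieties of dimension $p$, the $h_j$ are rational functions on them, and $\sum\operatorname{div}h_j=0$.

The regulator of $\xi$ in real Deligne–Beilinson cohomology is represented by a real $(p-1,p-1)$-form $g$ on $\mathcal X(\mathbf C)$, with logarithmic singularities at the boundary and with $dd^cg=0$ (see [Bu]). The form $d^cg$ represents $\pm\operatorname{cl}(\xi)$. On $\mathcal X_\ell(\mathbf C)$ we have the equality of currents
$$g\equiv\sum\log|h_j|\,\delta_{W_j}\pmod{\operatorname{im}\partial+\operatorname{im}\bar\partial}.\tag{4.1}$$

**4.1.1. Proposition.** $\int_{\mathcal U}g\wedge\omega_f=0$ *for every $f$.*

**Deduction of the Main Lemma.** Let $x\in N_a^0$. By 4.1.1 and 3.6 b), $c_f\rho_f(x)=0$. By 3.4, $\rho_f(x)=0$ whenever $L'(f,\frac12)\ne0$. By 3.3.1, the same holds for every $f$ which is not exceptional. By 3.5, these conditions define a space of dimension $e_{2p}$. ∎

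The rest of the section proves 4.1.1. We first express the integral as a cohomological pairing. We then interpret this pairing, on rational classes, as a height.

**4.2. Lemma.** *There is a closed moderate form $\beta$ on $\mathcal U$ with the following property. Let $\omega$ be a toric $(p,p)$-form of torus degree $p$ on $\mathcal U$ or $\mathcal U_\ell$. Assume that it is supported in a compact range of $t$ and decays exponentially at the cusps of the $w$-plane. If $\int g\wedge s_{1/\tau}^*\omega$ is constant for $\tau$ near $1$, then*
$$\int g\wedge\omega=\int\beta\wedge\omega.$$

**Proof.** Let $g_0$ be the average of $g$ over the tori. The substitution $\mathbf z\mapsto\tau\mathbf z$ acts on toric forms. In torus degree $j$ it equals $\tau^js_\tau^*$. Let $\mathcal L$ be its derivative at $\tau=1$. It preserves types and commutes with $\partial$ and $\bar\partial$.

Let $\iota$ be contraction with the field $-2i\sum\mathbf y_l\,\partial/\partial\bar{\mathbf z}_l$, and put $\Lambda=\mathcal L-(d\iota+\iota d)$. This derivation kills toric functions and the $d\mathbf y_l$, and fixes the $d\mathbf z_l$. So it counts the factors $d\mathbf z_l$ in the coframe $(d\mathbf z,d\mathbf y)$. Therefore $Q(\Lambda)=0$ on $F^p$, where
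$$Q(s)=\prod_{j=p}^{2p-1}(s-j).$$

The operators $\mathcal L$ and $\Lambda$ commute with each other and with $d$. Together with $\iota$, they preserve $F^p$ and moderate growth. The form $\partial g_0$ is closed and lies in $F^p$. Since $Q(\mathcal L)-Q(\Lambda)$ is divisible by $d\iota+\iota d$, we get $Q(\mathcal L)\partial g_0=d\eta$ with a moderate $\eta\in F^p$. Hence
$$\beta=\bigl(Q(\mathcal L)g_0-\eta-\bar\eta\bigr)/Q(p-1)$$
is closed. Since the dimension is $2p-1$, we have $\eta\wedge\omega=\bar\eta\wedge\omega=0$.

Only the part of $g_0$ of torus degree $p-1$ pairs with $\omega$. The hypothesis says that $\int s_\tau^*g_0\wedge\omega$ is constant. Therefore $\int Q(\mathcal L)g_0\wedge\omega=Q(p-1)\int g_0\wedge\omega$, as required. ∎

**4.3. Piecewise linear functions.** Write $B_\ell=\Sigma\times\mathbf R_{>0}$, where $\Sigma$ is the manifold $\{t=1\}$. Suspension gives
$$H^{p-1}_c(\Sigma,\wedge^pM)\cong H^p_c(B_\ell,\wedge^pM).$$
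Let $\mathcal F$ be the sheaf on $\Sigma$ of continuous functions of $\mathbf y$ which are homogeneous of degree one and piecewise given by sections of $M$. It is c-soft: on a fine simplicial subdivision, a section extends by assigning the value zero to the remaining rays.

The inclusion $M\subset\mathcal F$ gives the Koszul resolution $\wedge^pM\to\mathcal K^\bullet(\mathcal F)$, with
$$\mathcal K^j=\wedge^{p-1-j}M\otimes\operatorname{Sym}^{j+1}\mathcal F\quad(0\le j<p),\qquad\mathcal K^p=\operatorname{Sym}^p(\mathcal F/M).$$
All products are over $\mathbf Q$. The tensor product of a c-soft sheaf with any sheaf of vector spaces is c-soft. So $\mathcal K^j$ is c-soft for $j<p$.

For the same reason, the surjection $\Gamma_c(\mathcal F)^{\otimes(p-1)}\otimes\mathcal F\to\mathcal F^{\otimes p}$ has a c-soft kernel. Hence $\operatorname{Sym}^p\Gamma_c(\mathcal F)$ maps onto $\Gamma_c(\mathcal K^{p-1})$.

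Consequently, every class in $H^{p-1}_c(\Sigma,\wedge^pM)$ is represented by a polynomial $\Pi\in\operatorname{Sym}^p\Phi$, where $\Phi\subset\Gamma_c(\mathcal F)$ is finite-dimensional. The cocycle condition says that every point has a neighbourhood $O$ with
$$\Pi\in\Phi_O\cdot\operatorname{Sym}^{p-1}\Phi,\tag{4.2}$$
where $\Phi_O$ consists of the functions in $\Phi$ which are linear on $O$.

**4.4. Hermitian line bundles.** Put $R=\mathbf Z[1/\ell,\zeta_\ell]$. We use the following facts ([FC], Chapters IV and VI; [L]).

The scheme $\mathcal X_\ell$ has smooth projective toroidal compactifications $\overline{\mathcal X}$ over $R$, whose boundary has relative normal crossings. The cone decomposition can be taken arbitrarily fine. Along its fibre over the standard zero-dimensional cusp, $\overline{\mathcal X}$ is formally a quotient of the torus embedding over $R$ whose characters are the level $\ell$ monomials $q$. Under each complex embedding of $R$, this description agrees with the analytic one by $\mathcal U_\ell$.

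Given $\Pi$, choose the decomposition so that all $\varphi\in\Phi$ are linear on its cones. We also require the following of each ray $i$ whose star meets the support of $\Phi$: the star lies over one of the sets $O$ of (4.2). For such a ray put $\Phi_i=\Phi_O$. Its boundary divisor $D_i$ is a complete toric variety over the cusp. For all other boundary components $D_i$ put $\Phi_i=\Phi$. In every case
$$\Pi\in\Phi_i\cdot\operatorname{Sym}^{p-1}\Phi.\tag{4.3}$$

For the maximal cones $\sigma$, choose equivariantly smooth toric functions $\chi_\sigma$ with the following properties:

1. Each has compact support in the chart of $\sigma$, close to the cusp.
2. Their sum is $1$ near the fibre over the cusp.
3. Near each boundary point they depend only on the absolute values of the monomials invertible there.

For $\varphi\in\Phi$, let $\varphi_\sigma$ be the linear function equal to $\varphi$ on $\sigma$, and put
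$$\tilde\varphi=\sum_\sigma\chi_\sigma\varphi_\sigma.$$
This is a Green function for the boundary $\mathbf Q$-divisor $D_\varphi$ defined by $\varphi$. The rule $-\log\|1\|=\tilde\varphi$, applied at each complex embedding, makes $\mathcal O(D_\varphi)$ a hermitian $\mathbf Q$-line bundle $\overline L_\varphi$. It depends linearly on $\varphi$.

Let $\varphi\in\Phi_i$. Near $D_i$ only the cones containing $i$ contribute to $\tilde\varphi$. So, after clearing denominators, $\tilde\varphi=-\log|q|$ there for a single monomial $q$, possibly $q=1$. This monomial is an equation of $D_\varphi$ along $D_i$ over $R$. Thus
$$\overline L_\varphi|_{D_i}\ \text{is trivial as a hermitian }\mathbf Q\text{-line bundle over }R\qquad(\varphi\in\Phi_i).\tag{4.4}$$

Let $\omega_\Pi$ be the form obtained from $\Pi$ by substituting $dd^c\tilde\varphi$ for $\varphi$. It is a closed toric $(p,p)$-form of torus degree $p$. By (4.3) it vanishes near the boundary. So it has compact support, and can be regarded as a form on $\mathcal U_\ell$ or on $\mathcal X_\ell(\mathbf C)$.

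**4.4.1. Lemma.** *The class of $\omega_\Pi$ is the suspension of $[\Pi]$, multiplied by a nonzero rational number depending only on $p$.*

**Proof.** The Koszul resolution is also defined for the sheaves of continuous and of smooth functions on $B_\ell$. In the smooth case it maps to the de Rham resolution by
$$m_1\wedge\dots\wedge m_{p-1-j}\otimes h_0\cdots h_j\ \longmapsto\ \lambda_j\,d^cm_1\wedge\dots\wedge d^cm_{p-1-j}\wedge\sum_id^ch_i\prod_{l\ne i}dd^ch_l$$
for $j<p$, and by $h_1\cdots h_p\mapsto\lambda_p\prod dd^ch_l$ in degree $p$. Since $dd^cm=0$ for $m\in M$, this is a morphism of resolutions for suitable $\lambda_j\in\mathbf Q^*$. So $\lambda_p\omega_\Pi$ has the same class as the compactly supported section $\Pi(\tilde\varphi)$ of $\mathcal K^p$.

Now use continuous functions, and substitute $s\tilde\varphi+(1-s)\chi(t)\varphi$ for $\varphi$, with $0\le s\le1$. These functions vanish for small $t$ and outside a compact subset of $\Sigma$. A point over that subset with large $t$ lies in the star of some ray $i$ and close to $D_i$. For $\varphi\in\Phi_i$, the functions $\tilde\varphi$ and $\chi\varphi$ agree near that point with the same section of $M$. By (4.3), the resulting section of $\mathcal K^p$ on $B_\ell\times[0,1]$ has compact support.

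We may therefore replace $\tilde\varphi$ by $\chi\varphi$. The section $\Pi(\chi\varphi)$ of $\mathcal K^{p-1}$ is zero for small $t$ and equals the cocycle $\Pi$ for large $t$. So its differential represents the suspension of $[\Pi]$. ∎

**4.5. The product formula.** Call a class in $H^p_c(B,\wedge^pM)\subset H^{2p}_c(\mathcal U)$ *null* if it pairs to zero with the pullback of $H^{2p-2}(\mathcal X)$. This condition is defined over $\mathbf Q$.

**4.5.1. Lemma.** *If $\kappa$ is a rational null class, then $\langle\beta,\kappa\rangle=0$.*

**Proof.** By 4.3 and 4.4.1, the pullback of $\kappa$ to $\mathcal U_\ell$ is represented by some $\omega_\Pi$. Substituting $\overline L_\varphi$ in $\Pi$, we obtain a height $\operatorname{ht}_\Pi$ on cycles of absolute dimension $p$ in $\overline{\mathcal X}$ (see [BGS]). It takes values in $\mathbf R/\mathbf Q\log\ell$; the ambiguity comes from extending $\overline{\mathcal X}$ and the line bundles over the prime $\ell$.

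Choose the chain $\sum(W_j,h_j)$ invariant under $Sp_4(\mathbf Z/\ell)$. Taking closures over $R$, write
$$\sum\operatorname{div}h_j=Z_\partial+\sum_{\mathfrak q}Z_{\mathfrak q}.$$
Here $Z_\partial$ is horizontal and contained in the boundary, and $Z_{\mathfrak q}$ lies over the prime $\mathfrak q$ of $R$.

The height of $\operatorname{div}h_j$ is the sum of the integrals $\int_{W_j(\mathbf C)}\log|h_j|\,\omega_\Pi$ over the complex embeddings. Since $\xi$ is defined over $\mathbf Q$, formula (4.1) holds with the same $g$ at each of them. Hence
$$(\ell-1)\int_{\mathcal U_\ell}g\wedge\omega_\Pi\equiv\operatorname{ht}_\Pi(Z_\partial)+\sum_{\mathfrak q}\operatorname{ht}_\Pi(Z_{\mathfrak q})\pmod{\mathbf Q\log\ell}.$$

Each component of $Z_\partial$ lies in some $D_i$. Its height vanishes by (4.3), (4.4) and multilinearity.

The height of $Z_{\mathfrak q}$ is $\log N\mathfrak q$ times the degree of $\Pi(c_1(L_\varphi))$ on $Z_{\mathfrak q}$. By specialization in $\ell$-adic cohomology, $Z_{\mathfrak q}$ defines a class in $H^{2p-2}(\overline{\mathcal X}(\mathbf C),\mathbf Q_\ell)$. The degree is the pairing of $[\omega_\Pi]$ with the restriction of this class to $\mathcal X_\ell(\mathbf C)$.

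The boundary has relative normal crossings, so specialization is an equivariant isomorphism on the open part. The restricted class is thus invariant under $Sp_4(\mathbf Z/\ell)$, and comes from $\mathcal X$. Since $\kappa$ is null, the degree is zero. We conclude that
$$\int_{\mathcal U_\ell}g\wedge\omega_\Pi\in\mathbf Q\log\ell.\tag{4.5}$$

For $\tau$ near $1$, the functions $\chi_\sigma(\mathbf y/\tau)$ again satisfy the conditions of 4.4. They produce the form $s_{1/\tau}^*\omega_\Pi$. By (4.5), the continuous function $\tau\mapsto\int g\wedge s^*_{1/\tau}\omega_\Pi$ takes values in a countable set. So it is constant.

Lemma 4.2 now shows that the integral (4.5) equals $\langle\beta,\kappa\rangle$ times the degree of $\mathcal U_\ell\to\mathcal U$. Neither $\beta$ nor $\kappa$ depends on $\ell$. Therefore
$$\langle\beta,\kappa\rangle\in\mathbf Q\log3\cap\mathbf Q\log5=0.\qquad∎$$

**4.6. Proof of Proposition 4.1.1.** By (3.3), $\omega_f=(\chi t)''\,dt\wedge d^ct\wedge\phi_f$. This is a closed toric $(p,p)$-form of torus degree $p$. By 3.3, applied to $d^ct\wedge\phi_f$, it has a class in $H^p_c(B,\wedge^pM)\otimes\mathbf C$. By 3.6 a) this class is null, so it is a complex combination of rational null classes. Lemma 4.5.1 gives $\int\beta\wedge\omega_f=0$.

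On the other hand,
$$s_{1/\tau}^*\omega_f-\omega_f=dd^c\bigl((\chi(t/\tau)-\chi(t))\,t\,\phi_f\bigr).$$
The form in parentheses is supported in a compact range of $t$ and decays exponentially. Since $dd^cg=0$, the integral $\int g\wedge s^*_{1/\tau}\omega_f$ does not depend on $\tau$. By Lemma 4.2,
$$\int g\wedge\omega_f=\int\beta\wedge\omega_f=0.$$

This completes the proof of the Main Lemma, and of Theorems 0.3.1 and 0.3.2. ∎
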